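\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{qst}[Thm]{Question}
\newtheorem{cnv}[Thm]{Convention}
\newtheorem{ntn}[Thm]{Notation}
\newtheorem{exa}[Thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Zh}{\mathcal{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fr}{*_{\operatorname{r}}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ind}{\operatorname{Ind}}
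\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}

\title[Group actions on reduced free products]{A classification theorem for group actions on reduced free products}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L09, 46L35, 46L55, 19K35}

\begin{document}

\begin{abstract}
Let $G$ be a countable amenable group, acting by the free Bernoulli shift on an infinite reduced free product $D$ of copies of $C([0,1])$. Let $A$ and $B$ be separable unital nuclear C*-algebras with actions of $G$ and faithful invariant tracial states. Suppose they satisfy the equivariant Universal Coefficient Theorem for the finite subgroups of $G$. Then the actions on $A\fr D$ and $B\fr D$ are cocycle conjugate if and only if there is a $KK^G$-equivalence from $A$ to $B$ which preserves the class of the identity and the trace on $K_0$ of the crossed product.

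For finite groups we also obtain classification up to conjugacy. If the equivalence is given by a trace preserving homomorphism, the Universal Coefficient Theorem is not needed.

As one consequence, if $G$ is torsion free then the free Bernoulli shift freely absorbs every action of $G$ on the Jiang-Su algebra.
\end{abstract}

\maketitle

\section{Introduction}

We classify a family of actions of amenable groups on reduced free products. The algebras acted on are simple and stably finite, but not nuclear. Let $G$ be a countable amenable group, and let $D$ be the reduced free product of copies of $C([0,1])$, with Lebesgue measure, indexed by $G\times\N$. Permuting the copies gives an action of $G$, the free Bernoulli shift. Let $A$ be a nuclear C*-algebra with an action of $G$ and a faithful invariant tracial state. We show that, up to cocycle conjugacy, the action on $A\fr D$ is determined by the $KK^G$-equivalence class of $A$, the class of its identity, and the trace on $K_0(A\rtimes G)$. For instance, if $G$ is torsion free, then for every action on the Jiang-Su algebra $\Zh$ there is a cocycle conjugacy
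\[
\Zh\fr D\cong D .
\]

The model for this statement is the dynamical Kirchberg-Phillips theorem of Gabe and Szab\'o \cite{GS2}, which classifies outer actions of countable amenable groups on Kirchberg algebras by $KK^G$. Its von Neumann algebraic ancestor is Ocneanu's theorem \cite{Oc}. For stably finite nuclear algebras, see the recent preprint \cite{SO}.

The classification of reduced free products themselves began with Hirshberg and Phillips \cite{HP}, who showed that infinite free products absorb suitable nuclear algebras with the K-theory of $\C$. Building on the isomorphism of the free group factors \cite{OAI}, Shlyakhtenko \cite{Sh2} proved absorption theorems for finite free products. Elliott, Li, and Niu \cite{ELN} then classified free products of nuclear algebras satisfying the Universal Coefficient Theorem (UCT), after taking the free product with $D$, by the Elliott invariant. (They report that White and collaborators obtained this independently.) They also showed that every algebra in their class has the form $A\fr D$ with $A$ nuclear. By \cite{Sh2}, the class contains $\Zh\fr\Zh$ and $C^*_{\mathrm r}(F_n)$ for $n\geq 2$. So our theorems concern actions on the algebras of \cite{ELN}, and for the trivial group they recover the isomorphism criterion for $A\fr D$ given there.

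Let $A$ and $B$ be separable, unital, and nuclear, with actions of $G$ and faithful invariant tracial states. The main theorems give a cocycle conjugacy $A\fr D\cong B\fr D$ in each of the following situations.
\begin{enumerate}
\item The algebras satisfy the equivariant UCT for each finite subgroup of $G$, and some invertible $\kappa\in KK^G(A,B)$ preserves the class of the identity and the trace on $K_0$ of the crossed product. The existence of $\kappa$ is also necessary.
\item Some unital equivariant trace preserving homomorphism $A\to B$ is a $KK^G$-equivalence. No UCT is assumed.
\end{enumerate}
If $G$ is torsion free, the UCT hypothesis in (1) is the usual one and places no restriction on the actions.

We do not classify all actions on these algebras. When $G$ is infinite, our invariant cannot do so: the theorems already fail if $A$ is a free product of two nuclear algebras (Example~\ref{E_Two}). They also fail for nonamenable groups (Example~\ref{E_Nonam}).

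The outline of the proof follows earlier work. From \cite{HP} we take the idea of applying uniqueness theorems only to a nuclear free factor and extending the resulting inner automorphisms over the other factors. We use the approximation criterion of \cite{Sh2} and, as in \cite{ELN}, verify it by two applications of uniqueness. Maps are constructed and compared in the trace-kernel extension, following Schafhauser \cite{Sc1} and \cite{CGSTW}, and (2) is an analog of Schafhauser's $KK$-rigidity theorem \cite{Sc2}.

Two further ideas let us treat arbitrary amenable groups. First, a sufficiently free semicircular element acts on the trace-kernel ideal as a creation operator. This allows us to copy any equivariant Hilbert module into that ideal (Lemma~\ref{L_Realize}). The stable uniqueness theorem of \cite{GS1} then yields both existence and uniqueness, without strict comparison, absorbing extensions, or the general $KK$-uniqueness theorem of \cite{Sz2}. (Toeplitz relations are also used in the theory of selfless algebras; see \cite{Ro}.) Second, we never compute the secondary invariant which, for the trivial group, is algebraic $K_1$. In the two places where it must vanish, a symmetry argument shows that it is equal to twice itself.

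Section~\ref{S_Pre} collects what we need about free products, ultrapowers, and $KK^G$. Section~\ref{S_Main} contains the main theorems, their proofs, and some consequences. Section~\ref{S_Open} gives counterexamples and open problems.

\begin{ntn}
Throughout, $G$ is a countable amenable group. A \emph{$G$-algebra} is a C*-algebra with an action of $G$, written $x\mapsto g(x)$. A \emph{tracial $G$-algebra} is a separable unital $G$-algebra with a given faithful invariant tracial state. All traces are called $\tau$. We write $\wh A=A\rtimes G$, with standard unitaries $\lambda_g$ and trace $\tau(a\lambda_g)=\delta_{g,1}\tau(a)$. Reduced free products are amalgamated over $\C$ and carry the free product action.
\end{ntn}

\begin{cnv}\label{C_Mor}
We use the cocycle category of \cite{Sz1}. A \emph{morphism} $A\to C$ of unital $G$-algebras is a unital homomorphism $\ph$ together with unitaries $w_g\in C$ such that
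\[
w_{gh}=w_g\,g(w_h)\qquad\text{and}\qquad \ph(g(a))=w_g\,g(\ph(a))\,w_g^*.
\]
Equivalently, it is a unital homomorphism $\wh\ph\colon\wh A\to\wh C$ with $\wh\ph(A\lambda_g)\subseteq C\lambda_g$, where $\wh\ph(\lambda_g)=w_g\lambda_g$. Equations and congruences between morphisms include the cocycles, and isomorphisms are cocycle conjugacies. A morphism is \emph{equivariant} if $w=1$, and \emph{tracial} if it preserves $\tau$. A unitary $z\in C$ gives a morphism $\Ad(z)$ with cocycle $z\,g(z)^*$. We write $\ph\sim\psi$ if $\psi=\Ad(z)\ph$ for some $z$.
\end{cnv}

\section{Preliminaries}\label{S_Pre}

We realize $D$ as the C*-algebra generated by a free semicircular family $s_{g,i}$, for $g\in G$ and $i$ in a countably infinite set $\Lambda$, with $h(s_{g,i})=s_{hg,i}$. Usually $\Lambda=\N$.

Let $A$ be a tracial $G$-algebra, and set
\[
H_A=\ell^2(G\times\N)\otimes L^2(A,\tau),
\]
with $A$ acting on the second factor and $G$ acting diagonally. The Toeplitz algebra $\cT(A)$ of the correspondence $H_A\otimes A$ is the universal C*-algebra generated by a unital copy of $A$ and elements $L_j$, for $j\in G\times\N$, subject to
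\begin{equation}\label{E_Toep}
L_j^*aL_{j'}=\delta_{j,j'}\tau(a)\qquad(a\in A).
\end{equation}
The subalgebra generated by $A$ and the elements $s_j=L_j+L_j^*$ is $A\fr D$. Moreover, (\ref{E_Toep}) holds for all $a$ in the algebra generated by $A$ and the $s_{j''}$ with $j''\neq j,j'$. See \cite{Pi}, \cite{Sh1}, and \cite[Chapter~4]{BO}. The algebra $A\fr D$ is simple with a unique tracial state \cite{Av}. Its crossed product is the reduced free product of $\wh A$ and $C^*(s_{1,i}:i\in\N)$.

If $(\psi,w)\colon A\to C$ is a tracial morphism of tracial $G$-algebras, the elements $w_gL_{g,i}w_g^*$ satisfy (\ref{E_Toep}) over $\psi(A)$. So $\psi$ has a unique extension
\[
\psi*D\colon A\fr D\to C\fr D
\]
which fixes every $s_{1,i}$. This construction is functorial, and it also works for finite $\Lambda$.

The next lemma is Pimsner's argument \cite{Pi}, restricted to the semicircular subalgebra as in \cite{Ge}.

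\begin{Lemma}\label{L_KK}
The inclusion $A\to A\fr D$ is a $KK^G$-equivalence.
\end{Lemma}

\begin{proof}
Let $\pi_0$ be the representation of $\cT(A)$ on the Fock module $\cF$. Let $\pi_1$ be zero on the vacuum summand and $\pi_0\otimes1$ on its complement $\cF\otimes_A(H_A\otimes A)$. These representations are equivariant and differ by compact operators. Restricted to $A\fr D$, they define a left inverse for the inclusion.

The product in the other order is represented by $(\pi_0\otimes1,\pi_1\otimes1)$ on $\cF\otimes_A(A\fr D)$. On $\cF\otimes_A\cT(A)$, let $L_j^{(0)}$ be left multiplication by $L_j$ on the vacuum summand. For $r\in[0,\pi/2]$, send $a\in A$ to $\pi_0(a)\otimes1$, and send $L_j$ to
\[
\pi_1(L_j)\otimes1+\cos(r)\bigl(\pi_0(L_j)-\pi_1(L_j)\bigr)\otimes1+\sin(r)L_j^{(0)}.
\]
The three terms have orthogonal ranges, and (\ref{E_Toep}) holds. This gives an equivariant homotopy from $\pi_0\otimes1$ to $\id\oplus(\pi_1\otimes1)$. The images of $A$ and of the $s_j$ preserve $\cF\otimes_A(A\fr D)$, and on that module they differ from their images under $\pi_1\otimes1$ by compact operators. So this product is also the identity.
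\end{proof}

\begin{ntn}\label{N_T}
From now on $T$ is an algebra of the form $T_0\fr D$, with $T_0$ any tracial $G$-algebra, and $\om$ is a free ultrafilter on $\N$. Let $T_\om$ be the norm ultrapower, and consider the trace-kernel extension
\[
0\longrightarrow J\longrightarrow T_\om\stackrel{q}{\longrightarrow}N\longrightarrow0,
\qquad J=\{x\in T_\om:\tau(x^*x)=0\}.
\]
The quotient $N$ is the tracial ultrapower of the weak closure of $T$ \cite{KR}. It is a $\mathrm{II}_1$ factor, so its unitaries are exponentials and lift to $T_\om$. The iterated ultrapowers $T_{\om^2}=(T_\om)_\om$ and $T_{\om^3}$ are ultrapowers for free ultrafilters on countable sets, so all our results apply to them.
\end{ntn}

We use Kirchberg's $\ep$-test \cite{KR} in the following form. Suppose we are given countably many conditions on countably many bounded elements of $T_\om$, expressed using the algebraic operations, the action, the norm, and the trace. If any finitely many can be satisfied approximately, then all can be satisfied exactly. In particular, for morphisms from a separable algebra to $T_\om$, approximate unitary equivalence implies unitary equivalence, and so does unitary equivalence in $(T_\om)_\om$.

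\begin{Def}\label{D_Fresh}
For $\Lambda_0\subseteq\Lambda$, let $T(\Lambda_0)$ be generated by $T_0$ and the $s_{g,i}$ with $i\in\Lambda_0$. Every separable subset $E\subseteq T_\om$ is contained in $\prod_\om T(\Lambda_n)$ for some finite sets $\Lambda_n$. Given such sets and injective maps $i(n,\cdot)\colon\N\to\Lambda\setminus\Lambda_n$, the elements
\[
t_{g,k}=(s_{g,i(n,k)})_{n\in\N}\in T_\om\qquad(g\in G,\ k\in\N)
\]
form a \emph{fresh family} for $E$. A family is fresh for a morphism if it is fresh for its range and its cocycle.
\end{Def}

A fresh family is a free semicircular family, free from $C^*(E)$, and $h(t_{g,k})=t_{hg,k}$. It follows that the action on $N$ is outer. Indeed, if $g\neq1$ and $t$ is fresh for a unitary $u$, then $ut_{1,1}u^*$ is orthogonal to $t_{g,1}$. Also, $t_j=L_j+L_j^*$ for elements $L_j\in\cT(T_0)_\om$ which satisfy (\ref{E_Toep}) over $\prod_\om T(\Lambda_n)$.

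\begin{Lemma}\label{L_Create}
Let $E\subseteq T_\om$ be a separable unital subalgebra and let $t$ be fresh for $E$. For $x\in E$ and $c,d\in E\cap J$, we have
\[
c^*t_j\,x\,t_{j'}d=\delta_{j,j'}\tau(x)c^*d .
\]
\end{Lemma}

\begin{proof}
We have $\|L_j^*d\|^2=\|L_j^*dd^*L_j\|=\tau(dd^*)=0$. Hence $t_jd=L_jd$, and likewise for $c$. Now apply (\ref{E_Toep}).
\end{proof}

Here is the intertwining argument we need; compare \cite[Section~1]{Sh2}.

\begin{Lemma}\label{L_Int}
Let $\psi\colon A\to C$ be a tracial morphism of tracial $G$-algebras. Suppose that a sequence of cocycle automorphisms of $C\fr D$ induces an automorphism $\gamma$ of $(C\fr D)_\om$ such that
\[
\gamma\psi=\psi\qquad\text{and}\qquad\gamma|_C=(\psi*D)_\om Y
\]
for some morphism $Y\colon C\to(A\fr D)_\om$. Then there is a cocycle conjugacy $A\fr D\to C\fr D$. It can be chosen arbitrarily close to $\psi$ on any finite subset of $\wh A$.
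\end{Lemma}

\begin{proof}
Let $Q$ and $P$ be the crossed products of $A\fr D$ and $C\fr D$. Let $\iota\colon Q\to P$ be induced by $\psi*D$; it is injective because it preserves the trace. We claim that for finite sets $F\subseteq Q$ and $F'\subseteq P$, and for $\ep>0$, some cocycle automorphism $\beta$ of $C\fr D$ satisfies
\[
\|\wh\beta\iota(x)-\iota(x)\|<\ep\quad(x\in F),\qquad
\dist\bigl(\wh\beta(y),\iota(Q)\bigr)<\ep\quad(y\in F').
\]
We may assume that $F$ and $F'$ involve only the $s_{g,i}$ with $i\leq m$. Write $D=D'\fr D''$, where $D'$ is generated by these elements. Since $D''\cong D$, the hypothesis gives automorphisms $\gamma_n$ of $C\fr D''$. On $P$, their extensions $\gamma_n*D'$ fix $s_{1,1},\ldots,s_{1,m}$. Along $\om$, they converge to the identity on $\wh\psi(\wh A)$ and carry $\wh C$ into $\iota(Q)$. This proves the claim.

Let $(x_j)$ and $(y_j)$ be dense in $Q$ and $P$. Choose $\beta_n$ inductively from the claim, with summable tolerances $\ep_n$, and set $\iota_n=\wh\beta_1^{-1}\cdots\wh\beta_n^{-1}\iota$. At stage $n$, let $F'$ consist of $\wh\beta_{n-1}\cdots\wh\beta_1(y_j)$ for $j\leq n$. Then $y_1,\ldots,y_n$ are within $\ep_n$ of $\iota_n(Q)$. Let $F$ at stage $n$ contain $x_1,\ldots,x_n$, the prescribed finite subset of $\wh A$, and the elements of $Q$ used for these approximations at all earlier stages. Then $\iota_n$ converges pointwise to an isometric homomorphism with dense range. The limit respects the gradings by $G$, so it comes from a cocycle conjugacy.
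\end{proof}

We turn to $KK^G$. If $C$ is not separable, $KK^G(A,C)$ means the direct limit over the separable invariant subalgebras of $C$. Kasparov products are written as compositions.

Let $A$ be a tracial $G$-algebra. A \emph{covariant module} over a $G$-algebra $C$ is a countably generated Hilbert $C$-module with a compatible action of $G$ and a unital covariant representation of $A$. We use one letter $\rho$ for both, so that $\rho(x)$ is defined for $x\in A\cup G$. The standard structure on $H_A\otimes C$ is called $\pi$. Two structures $\rho_0,\rho_1$ on the same module form a \emph{Cuntz pair} if all operators $\rho_0(a)-\rho_1(a)$ and $\rho_0(g)\rho_1(g)^{-1}-1$ are compact. Such a pair has a class $[\rho_0,\rho_1]\in KK^G(A,C)$. This class is homotopy invariant, is unchanged by conjugating $\rho_0$ by a unitary in $1+\cK$, and satisfies $[\rho_0,\rho_1]+[\rho_1,\rho_2]=[\rho_0,\rho_2]$. See \cite{Th} and \cite{GS1}.

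A morphism $(\ph,w)\colon A\to C$ makes $C$ and its invariant ideals into covariant modules, with $g$ acting by $c\mapsto w_g\,g(c)$. We call this structure $\ph$ as well. It defines a class $[\ph]\in KK^G(A,C)$, whose descent is $[\wh\ph]$. Two morphisms which agree modulo an invariant ideal form a Cuntz pair on that ideal.

\begin{Lemma}\label{L_Normal}
Let $C$ be a separable $G$-algebra and let $x\in KK^G(A,C)$.
\begin{enumerate}
\item If $x_*[1]=0$ in $K_0(C)$, then $x$ is the class of a Cuntz pair.
\item Suppose $C$ is unital and $x_*[1]=[1]$. Then there are covariant structures $\rho_1$ on $\cE=\ell^2\otimes C$ and $\rho_0$ on $C\oplus\cE$ with the following property. For every unital equivariant homomorphism $f\colon C\to C'$ and every morphism $\theta\colon A\to C'$, the structures $\rho_0$ and $\theta\oplus\rho_1$ over $C'$ form a Cuntz pair of class $f_*x-[\theta]$.
\end{enumerate}
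\end{Lemma}

\begin{proof}
Represent $x$ by covariant modules $\cE_0$ and $\cE_1$ and an operator $F\colon\cE_0\to\cE_1$ which, modulo compact operators, is a unitary intertwining the actions of $A$ and $G$. Its index is $x_*[1]$. Adding degenerate summands $H_A\otimes C$ makes both modules isomorphic to $\ell^2\otimes C$. In (1) the index of $F$ is zero. After adding one more such summand, $F$ is therefore a compact perturbation of a unitary, which we use to identify the two modules. In (2), argue in the same way with $F$ regarded as an operator $\cE_0\to C\oplus\cE_1$, which has index zero.
\end{proof}

\begin{Lemma}\label{L_Weak}
Assume $A$ is nuclear. Let $(\cE,\rho)$ be a covariant module over $C$, let $\xi_1,\ldots,\xi_r\in\cE$, let $F\subseteq A$ and $K\subseteq G$ be finite, and let $\ep>0$. Then there are $\eta_1,\ldots,\eta_r\in H_A\otimes C$ such that
\[
\bigl\|\langle\eta_i,\pi(a)\pi(g)\eta_j\rangle-\langle\xi_i,\rho(a)\rho(g)\xi_j\rangle\bigr\|<\ep
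\qquad(a\in F,\ g\in K,\ 1\leq i,j\leq r).
\]
\end{Lemma}

\begin{proof}
First ignore $G$. By nuclearity, the map $a\mapsto(\langle\xi_i,\rho(a)\xi_j\rangle)_{i,j}$ is a pointwise limit of compositions of completely positive maps $A\to M_n\to M_r(C)$. The second map has the form $x\mapsto\sum_kc_k^*xc_k$. Since $L^2(A,\tau)$ is a faithful representation, the first is approximated by maps $a\mapsto(\langle v_p,av_{p'}\rangle)_{p,p'}$ with $v_p\in\ell^2(\N)\otimes L^2(A,\tau)$. So the coefficients of $A$ on any finite set of vectors can be approximated in $\ell^2(\N)\otimes L^2(A,\tau)\otimes C$.

Now let $S\subseteq G$ be a F{\o}lner set. Apply the previous paragraph to the vectors $\xi_{i,h}=|S|^{-1/2}\rho(h)^{-1}\xi_i$ and the elements $h^{-1}(a)$, for $h\in S$, obtaining vectors $\eta_{i,h}$. Set $\eta_i=\sum_{h\in S}\pi(h)(\delta_1\otimes\eta_{i,h})$. Then
\[
\langle\eta_i,\pi(a)\pi(g)\eta_j\rangle=\sum_{h\in S\cap gS}h\bigl(\langle\eta_{i,h},h^{-1}(a)\eta_{j,g^{-1}h}\rangle\bigr).
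\]
With the $\xi_{i,h}$ in place of the $\eta_{i,h}$, this sum is $|S|^{-1}|S\cap gS|\,\langle\xi_i,\rho(a)\rho(g)\xi_j\rangle$.
\end{proof}

The following is a form of the stable uniqueness theorem of Gabe and Szab\'o, which extends that of Dadarlat and Eilers \cite{DE}.

\begin{Thm}\label{T_SU}
Assume $A$ is nuclear and $C$ is separable. Let $(\rho_0,\rho_1)$ be a Cuntz pair on a $C$-module $\cX$, with class zero. For every finite $F\subseteq A\cup G$ and $\ep>0$, there is a unitary $z\in1+\cK(\cX\oplus(H_A\otimes C))$ such that
\[
\|z(\rho_0(x)\oplus\pi(x))z^*-\rho_1(x)\oplus\pi(x)\|<\ep\qquad(x\in F).
\]
\end{Thm}

\begin{proof}
In \cite[Theorem~5.4]{GS1}, representations act on $\ell^2\otimes C$ and need not be unital, and the pair is assumed to be anchored. This means that it becomes null homotopic when $A$ is made to act as zero. The conclusion is that, for some further representation $\rho$, a path of unitaries in $1+\cK$ asymptotically conjugates $\rho_0\oplus\rho$ to $\rho_1\oplus\rho$, in norm at each point of $A\cup G$.

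We meet these hypotheses by adding summands on which $A$ acts as zero: first $\ell^2\otimes C$, and then the resulting pair of $G$-actions in the reverse order. The unitaries asymptotically commute with the projection by which $1_A$ acts. Compressing and taking polar parts, we get a unitary $z$ as in the statement, but with some covariant module $(\cE,\rho)$ in place of $H_A\otimes C$.

Lemma~\ref{L_Weak} gives a map $V$ from $\cE$ to the ultrapower of $H_A\otimes C$ which preserves inner products and intertwines $\rho$ with $\pi$. Applying $\id_\cX\oplus V$ to both vectors in each rank one operator gives an isometric homomorphism
\[
\Pi\colon\cK(\cX\oplus\cE)\to\cK(\cX\oplus(H_A\otimes C))_\om .
\]
It is the identity on $\cK(\cX)$ and is compatible with the actions of $A$ and $G$. The errors to be estimated are compact operators (after multiplying by $(\rho_1(g)\oplus\rho(g))^{-1}$ when $x=g$), and $\Pi$ carries the errors for $z$ to those for $\Pi(z)$. So almost every term of a sequence of unitaries representing $\Pi(z)$ will do.
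\end{proof}

The next result could be deduced from \cite{Co} and \cite{Oc}. Fresh families give a direct proof.

\begin{Prop}\label{P_vN}
Let $A$ be a nuclear tracial $G$-algebra. Any two tracial morphisms $A\to N$ are unitarily equivalent, and there is an equivariant one.
\end{Prop}

\begin{proof}
Let $(\theta_0,u)$ and $(\theta_1,v)$ be tracial morphisms. They extend normally to the weak closure $M$ of $A$, which is hyperfinite by \cite{Co}. Let $N_0$ be the invariant von Neumann algebra generated by their ranges and cocycles. A fresh family gives a free circular family $(c_g)_{g\in G}$, free from $N_0$, with $h(c_g)=c_{hg}$.

Let $F\subseteq A$ be finite, let $S$ be a F{\o}lner set, and let $\ep>0$. Choose a unital finite dimensional subalgebra $Q\subseteq M$, with matrix units $e^k_{ij}$, which is within $\ep$ in $\|\cdot\|_2$ of $h^{-1}(a)$ for all $a\in F$ and $h\in S$. Set
\[
z=\sum_{k,i}\tau(e^k_{11})^{-1/2}\theta_1(e^k_{i1})c_1\theta_0(e^k_{1i}),\qquad
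z_h=v_h\,h(z)\,u_h^*,\qquad Z=|S|^{-1/2}\sum_{h\in S}z_h .
\]
Then $Z$ is an $N_0$-valued circular element, and the conditional expectations of $Z^*Z$ and $ZZ^*$ onto $N_0$ are both $1$. In the formula for $\tau((Z^*Z)^n)$, every noncrossing pairing therefore contributes $1$. So $Z^*Z$ has the free Poisson distribution on $[0,4]$, which has no atoms. The same applies to each $z_h$, so $\|z_h\|=2$.

We have $\theta_1(x)z_h=z_h\theta_0(x)$ for $x\in h(Q)$, and $v_g\,g(z_h)u_g^*=z_{gh}$. The spaces $N_0c_hN_0$ are orthogonal. Hence, for $a\in F$ and $g\in G$,
\[
\|\theta_1(a)Z-Z\theta_0(a)\|_2\leq4\ep,\qquad
\|v_g\,g(Z)u_g^*-Z\|_2^2=|gS\triangle S|/|S| .
\]
The $\ep$-test now gives $Z\in N$ which intertwines $\wh\theta_0$ and $\wh\theta_1$ exactly, with $Z^*Z$ still free Poisson. Its polar part is the required unitary.

For existence, let $(S_n)$ be a F{\o}lner sequence. The elements $(|S_n|^{-1/2}\sum_{g\in S_n}s_{g,i})_n$ are invariant and form a free semicircular family. So the fixed point algebra $N^G$ contains a hyperfinite $\mathrm{II}_1$ factor. Since $\wh A$ is nuclear, there is a trace preserving embedding $j\colon\wh A\to N^G$. Then $j|_A$, with cocycle $j(\lambda_g)$, is a tracial morphism. Uniqueness for the algebra $\C$ shows that this cocycle is a coboundary. Conjugating removes it.
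\end{proof}

We will use the Higson-Kasparov theorem \cite{HK} in the form given in \cite[Sections 8 and~9]{MN}: every separable $G$-algebra $A$ is in the localizing subcategory of $KK^G$ generated by the algebras $C_0(G/H)\otimes A$ with $H$ finite. Since $KK^G(C_0(G/H)\otimes A,C)\cong KK^H(A,C)$, this gives
\begin{equation}\label{E_HK}
KK^H_*(A,C)=0\text{ for all finite }H\subseteq G\quad\Longrightarrow\quad KK^G_*(A,C)=0 .
\end{equation}
In particular, a class which is invertible in $KK^H$ for all finite $H$ is invertible in $KK^G$.

\begin{Def}
For a finite group $H$, the bootstrap class $\cB^H$ is the localizing subcategory of $KK^H$ generated by the algebras $\Ind_L^HM$, where $L$ is a subgroup of $H$ acting on a matrix algebra $M$. It consists of the separable $H$-algebras which are $KK^H$-equivalent to type~I algebras \cite{DEM}. We say that $A$ \emph{satisfies the UCT for $G$} if $A\in\cB^H$ for every finite subgroup $H\subseteq G$.
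\end{Def}

\begin{Prop}\label{P_UCT}
Suppose that $A$ satisfies the UCT for $G$.
\begin{enumerate}
\item Extensions of $G$-algebras give natural long exact sequences for $KK^G_*(A,-)$.
\item With $N$ as in Notation~\ref{N_T}, the following map is injective:
\[
\Theta\colon KK^G_*(A,N)\to\Hom(K_*(\wh A),\R),\qquad \Theta(x)=\tau\circ(x\rtimes G)_* .
\]
\item If $N'$ is another such factor, all unital equivariant homomorphisms $N\to N'$ induce the same map on $KK^G_*(A,-)$.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Let $C$ be the mapping cone of the natural inclusion of the ideal into the mapping cone of the quotient map. For $L$ and $M$ as above,
\begin{equation}\label{E_Gen}
KK^H_*(\Ind_L^HM,C)\cong K_*\bigl((M^{\mathrm{op}}\otimes C)\rtimes L\bigr),
\end{equation}
and this is zero by exactness of K-theory. So $KK^H_*(A,C)=0$ for finite $H$, and $KK^G_*(A,C)=0$ by (\ref{E_HK}). The Puppe sequence now gives (1).

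(2) The domain and codomain of $\Theta$ are cohomological functors of $A$ which take countable direct sums to products. For $A=C_0(G)$, the map $\Theta$ is the trace $K_*(N)\to\R\oplus0$, which is bijective. So $\Theta$ is bijective on the localizing subcategory generated by $C_0(G)$. By Brown representability \cite[Section~6]{MN}, there is an object $P$ of this subcategory and a class $P\to A$ which is an isomorphism on K-theory. Let $C$ be its cone. It is enough to show that $KK^G_*(C,N)=0$, for then $\Theta$ followed by restriction to $P$ is bijective.

Let $H$ be finite. Then $C\in\cB^H$. Also $C$ has trivial K-theory and satisfies the UCT, so $KK_*(C,N)=0$. Multiplication by the regular representation of $H$ on $KK^H_*(C,N)$ factors through $KK_*(C,N)$, so it is zero. On the other hand, this multiplication is bijective on $KK^H_*(C',N)$ for every $C'\in\cB^H$. It suffices to check that on generators. The action on $N$ is outer, so by (\ref{E_Gen}) the group is then the K-theory of a $\mathrm{II}_1$ factor, on which the regular representation acts as multiplication by $|H|$. Thus $KK^H_*(C,N)=0$, and (\ref{E_HK}) applies.

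(3) Such homomorphisms preserve the trace, so they commute with $\Theta$.
\end{proof}

\section{The main theorems}\label{S_Main}

We state both theorems first. Their proofs occupy most of this section, and are followed by corollaries and an example.

\begin{Thm}\label{T_Main}
Let $G$ be a countable amenable group, and let $A$ and $B$ be nuclear tracial $G$-algebras which satisfy the UCT for $G$. The actions on $A\fr D$ and $B\fr D$ are cocycle conjugate if and only if there is an invertible $\kappa\in KK^G(A,B)$ such that
\begin{equation}\label{E_Inv}
\kappa_*[1]=[1]\qquad\text{and}\qquad\tau\circ(\kappa\rtimes G)_*=\tau\ \text{ on }K_0(A\rtimes G).
\end{equation}
\end{Thm}

\begin{Thm}\label{T_Rigid}
Let $G$ be a countable amenable group, and let $A$ and $B$ be nuclear tracial $G$-algebras. If some tracial morphism $\psi\colon A\to B$ is a $KK^G$-equivalence, then the actions on $A\fr D$ and $B\fr D$ are cocycle conjugate.
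\end{Thm}

In what follows $A$ and $B$ are nuclear tracial $G$-algebras, and $T$, $J$, $q$, and $N$ are as in Notation~\ref{N_T}. Fix an equivariant tracial morphism $\theta\colon A\to N$. A \emph{lift} of $\theta$ is a morphism $\ph\colon A\to T_\om$ with $q\ph=\theta$; its cocycle lies in $1+J$. By Proposition~\ref{P_vN}, every tracial morphism $A\to T_\om$ is unitarily equivalent to a lift of $\theta$.

\begin{Lemma}\label{L_Realize}
Let $E\subseteq T_\om$ be a separable invariant unital subalgebra with $q(E)=\theta(A)$. Identify $\theta(A)$ with $A$, and set $J_0=E\cap J$. Let $(\cE,\rho)$ be a covariant module over $J_0$. Then there are a separable invariant subalgebra $K$ with $J_0\subseteq K\subseteq J$, which is an ideal in $E'=E+K$, and an equivariant homomorphism $\sigma\colon E'\to\cL(J_0\oplus\cE)$, such that:
\begin{enumerate}
\item $\sigma(x)=x\oplus\rho(q(x))$ for $x\in E$.
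\item $\sigma$ maps $K$ isomorphically onto $\cK(J_0\oplus\cE)$.
\end{enumerate}
In particular, $(\sigma,q)$ is isometric on $E'$.
\end{Lemma}

\begin{proof}
Let $t$ be fresh for $E$. By Lemma~\ref{L_Create}, the formula
\[
W(\delta_j\otimes q(x)\otimes c)=x\,t_jc\qquad(x\in E,\ c\in J_0)
\]
defines a linear map $W\colon H_A\otimes J_0\to J$ with $W(\xi)^*W(\eta)=\langle\xi,\eta\rangle$. It is equivariant, and $xW(\xi)=W(\pi(q(x))\xi)$ for $x\in E$.

Let $(\xi_i)$ be dense in $\cE$. By Lemma~\ref{L_Weak} and the $\ep$-test, there are $v_i\in T_\om$ with
\[
v_i^*\,x\,g(v_j)=\langle\xi_i,\rho(q(x))\rho(g)\xi_j\rangle\qquad(x\in E,\ g\in G).
\]
Then $\xi_i\mapsto v_i$ extends to a map $V\colon\cE\to J$ with $V(\xi)^*V(\eta)=\langle\xi,\eta\rangle$. Expanding the square of the difference in each case shows that $V$ is $J_0$-linear and equivariant, and that $xV(\xi)=V(\rho(q(x))\xi)$. In particular, $J_0V(\cE)=0$.

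Thus $\cX=J_0+V(\cE)$ is a copy of $J_0\oplus\cE$ inside $J$, invariant under $G$ and under left multiplication by $E$. Let $K$ be the closed span of $\cX\cX^*$, and let $\sigma$ be left multiplication on $\cX$.
\end{proof}

Let $\ph,\psi\colon A\to T_\om$ be tracial morphisms. By Proposition~\ref{P_vN}, there is a unitary $z$ such that $\Ad(z)\psi$ agrees with $\ph$ modulo $J$. Define
\[
d(\ph,\psi)=[\ph,\Ad(z)\psi]\in KK^G(A,J).
\]
This does not depend on $z$. Indeed, if $z'$ is another choice, then $q(z'z^*)$ lies in the von Neumann algebra of elements of $N$ commuting with $\wh{q\ph}(\wh A)$. So $z'z^*=e^{ih}k$, where $k\in1+J$, $h=h^*$, and $q(h)$ lies in this algebra. Conjugation by $k$ does not change the class, and conjugation by $e^{irh}$, for $r\in[0,1]$, gives a homotopy of Cuntz pairs.

It follows that $d$ depends only on unitary equivalence classes and that
\[
d(\ph,\psi)+d(\psi,\chi)=d(\ph,\chi).
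\]
Moreover $d(\ph,\psi)_*[1]=0$, and the image of $d(\ph,\psi)$ in $KK^G(A,T_\om)$ is $[\ph]-[\psi]$. Write $[A,T_\om]$ for the set of unitary equivalence classes of tracial morphisms $A\to T_\om$.

\begin{Prop}\label{P_Torsor}
Let $\ph\colon A\to T_\om$ be a tracial morphism. Then $\psi\mapsto d(\psi,\ph)$ is a bijection from $[A,T_\om]$ onto $\{x\in KK^G(A,J):x_*[1]=0\}$.
\end{Prop}

\begin{proof}
For injectivity, let $(\psi_0,u)$ and $(\psi_1,v)$ be lifts of $\theta$ with $d(\psi_0,\psi_1)=0$. Choose $E$ as in Lemma~\ref{L_Realize}, containing their ranges and cocycles, and so large that the Cuntz pair has class zero over $J_0$. Apply the lemma with $\cE=H_A\otimes J_0$. Given $F$ and $\ep$, let $z$ be the unitary from Theorem~\ref{T_SU}, and let $Z\in1+K$ satisfy $\sigma(Z)=z$. The elements
\[
Z\psi_0(a)Z^*-\psi_1(a)\qquad\text{and}\qquad Zu_g\,g(Z)^*-v_g
\]
lie in $K$. For $a,g\in F$, their images under $\sigma$ have norm less than $\ep$, and hence so do they. The $\ep$-test gives $\psi_0\sim\psi_1$.

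For surjectivity, we may assume that $(\ph,w)$ is a lift of $\theta$. Given $x$, choose $E$ containing the range and cocycle of $\ph$, and so large that $x$ comes from a class over $J_0$ which kills $[1]$. By Lemma~\ref{L_Normal}(1), this is the class of a Cuntz pair $(\rho_0,\rho_1)$ on a module $\cE$. Apply Lemma~\ref{L_Realize} to $(\cE,\rho_1)$. There are unique $\psi(a)\in\ph(a)+K$ and $v_g\in w_g+K$ with
\[
\sigma(\psi(a))=\ph(a)\oplus\rho_0(a),\qquad\sigma(v_g)=w_g\oplus\rho_0(g)\rho_1(g)^{-1}.
\]
Since $(\sigma,q)$ is injective and equivariant, $(\psi,v)$ is a lift of $\theta$. As $(J_0\oplus\cE)\otimes_{J_0}K\cong K$, the Cuntz pair $(\psi,\ph)$ on $K$ is induced from the pair $(\ph\oplus\rho_0,\ph\oplus\rho_1)$ over $J_0$. So $d(\psi,\ph)=x$.
\end{proof}

\begin{Cor}\label{C_Bij}
Let $\kappa\in KK^G(A,B)$ be invertible, with $\kappa_*[1]=[1]$. Suppose that $[B,T_\om]$ is not empty, and that a map $X\mapsto X^\sharp$ from $[B,T_\om]$ to $[A,T_\om]$ satisfies $d(X^\sharp,Y^\sharp)=d(X,Y)\circ\kappa$. Then this map is bijective.
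\end{Cor}

\begin{proof}
Under the bijections of Proposition~\ref{P_Torsor}, it becomes $x\mapsto x\circ\kappa$.
\end{proof}

\begin{Lemma}\label{L_Lift}
Suppose $\kappa\in KK^G(A,T)$ satisfies $\kappa_*[1]=[1]$, and that its image in $KK^G(A,N)$ is $[\theta]$. Then $\theta$ has a lift.
\end{Lemma}

\begin{proof}
By the $\ep$-test, it is enough to find preimages $x_a$ of the elements $\theta(a)$, and elements $y_g\in1+J$, which approximately satisfy any given finite set of the relations defining a contractive morphism. Let $F\subseteq A\cup G$ be a finite set containing the elements involved, and let $\ep>0$.

Take $\cE$, $\rho_0$, and $\rho_1$ from Lemma~\ref{L_Normal}(2). The Cuntz pair $(\rho_0,\theta\oplus\rho_1)$ has class zero over some separable invariant subalgebra $N_0\subseteq N$ containing $q(T)$ and $\theta(A)$. Theorem~\ref{T_SU} gives a unitary $z\in1+\cK(\ell^2)\otimes N_0$ for this pair. Since $N$ is a von Neumann algebra, $z$ is connected to $1$ over $N$. So it lifts to a unitary $\widetilde z\in1+\cK(\ell^2)\otimes C$, where $C\subseteq T_\om$ is separable and invariant, contains $T$, and satisfies $N_0\subseteq q(C)$.

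Set $J_0=C\cap J$ and $\cF=(\cE\otimes_TC)\oplus(H_A\otimes C)$. We have covariant structures
\[
\rho''=\rho_1\oplus\pi\ \text{ on }\cF,\qquad
\rho'=\widetilde z(\rho_0\oplus\pi)\widetilde z^*\ \text{ on }C\oplus\cF .
\]
Put $U_g=\rho'(g)(g\oplus\rho''(g))^{-1}$, and choose preimages $\widetilde a\in C$ of the elements $\theta(a)$. For $a,g\in F$, the operators $\rho'(a)-\widetilde a\oplus\rho''(a)$ and $U_g-1$ are compact and have norm less than $\ep$ modulo $J_0$. So they are within $\ep$ of elements $k_a,k_g\in\cK(J_0\oplus\cF J_0)$.

Apply Lemma~\ref{L_Realize} to $E=C\cap q^{-1}(\theta(A))$ and the module $(\cF J_0,\rho'')$. Regard $k_a$ and $k_g$ as elements of $K$, and set $x_a=\widetilde a+k_a$ and $y_g=1+k_g$. Their images under $q$ satisfy the required relations exactly. Their images under $\sigma$ are within $\ep$ of $\rho'(a)$ and $U_g$, which also satisfy these relations exactly. Since $(\sigma,q)$ is isometric and equivariant, the errors for $x_a$ and $y_g$ tend to zero with $\ep$.
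\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_Rigid}]
Let $j_A\colon A\to A\fr D$ and $j_B\colon B\to B\fr D$ be the inclusions. For every $T$, we have $d(X\psi,Y\psi)=d(X,Y)\circ[\psi]$.

Take $T=A\fr D$, and let $\theta'\colon B\to N$ be equivariant and tracial. Proposition~\ref{P_vN} gives $\theta'\psi\sim qj_A$. So $[\theta']$ is the image of $[j_A]\circ[\psi]^{-1}$, and $\theta'$ has a lift by Lemma~\ref{L_Lift}. Corollary~\ref{C_Bij} now gives a tracial morphism $X\colon B\to(A\fr D)_\om$ with $X\psi=j_A$.

Then $(\psi*D)_\om X\psi=j_B\psi$. By injectivity in Corollary~\ref{C_Bij}, for $T=B\fr D$, there is a unitary $u$ with $(\psi*D)_\om X=\Ad(u)j_B$. Apply Lemma~\ref{L_Int} with $C=B$ and $\gamma=\Ad(u)$.
\end{proof}

For Theorem~\ref{T_Main} we have to construct $\psi$, and its codomain will be $B\fr D$ rather than $B$. Each of these two issues is handled by the following observation.

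\begin{Lemma}\label{L_Sym}
Suppose $A$ satisfies the UCT for $G$. Let $\ph_1,\ph_2\colon A\to T_\om$ be tracial morphisms with $[\ph_1]=[\ph_2]$. Let $\om'$ be a free ultrafilter on a countable set, and let $\gamma\colon T_\om\to T_{\om'}$ be unital, equivariant, and trace preserving. Then $d(\gamma\ph_1,\gamma\ph_2)$ does not depend on $\gamma$.
\end{Lemma}

\begin{proof}
By Proposition~\ref{P_UCT}(1), we have $d(\ph_1,\ph_2)=\partial y$ for some $y\in KK^G_1(A,N)$. The map $\gamma$ is a map of trace-kernel extensions, so $d(\gamma\ph_1,\gamma\ph_2)=\partial(\gamma_*y)$. Apply Proposition~\ref{P_UCT}(3).
\end{proof}

\begin{Prop}\label{P_Exist}
Suppose $A$ satisfies the UCT for $G$, and let $\kappa\in KK^G(A,T)$ satisfy (\ref{E_Inv}). Then there is a tracial morphism $\psi\colon A\to T$ such that $[\psi]$ and $\kappa$ have the same image in $KK^G(A,T_\om)$.
\end{Prop}

\begin{proof}
By Proposition~\ref{P_UCT}(2), the image of $\kappa$ in $KK^G(A,N)$ is $[\theta]$. So $\theta$ has a lift $\ph$, by Lemma~\ref{L_Lift}. By exactness, $\kappa-[\ph]\in KK^G(A,T_\om)$ is the image of some $x\in KK^G(A,J)$. Since $K_1(N)=0$, the map $K_0(J)\to K_0(T_\om)$ is injective, so $x_*[1]=0$. Proposition~\ref{P_Torsor} gives a tracial morphism $\Psi\colon A\to T_\om$ with $[\Psi]=\kappa$.

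Represent $\wh\Psi$ by a sequence of functions $\psi_n$. For $r=2,3$ and $1\leq i\leq r$, let $\Psi_i\colon A\to T_{\om^r}$ be represented by $(n_1,\ldots,n_r)\mapsto\psi_{n_i}$. Since $\kappa$ is defined over $T$, we have $[\Psi_1]=[\Psi_2]$ over $T_{\om^2}$. The three order preserving coordinate projections $\N^3\to\N^2$ induce embeddings $T_{\om^2}\to T_{\om^3}$. By Lemma~\ref{L_Sym}, over $T_{\om^3}$ we have
\[
d(\Psi_1,\Psi_2)=d(\Psi_2,\Psi_3)=d(\Psi_1,\Psi_3).
\]
The third class is the sum of the first two. So all three vanish, and $\Psi_1\sim\Psi_2$ in $T_{\om^3}$.

Let $(x_j)$ enumerate the $\lambda_g$ and a countable dense subset of $A$. For functions $f,f'$ from $\{x_j\}$ to $\wh T$, define the pseudometric
\[
\delta(f,f')=\inf_u\sum_j2^{-j}\min\bigl(1,\|uf(x_j)u^*-f'(x_j)\|\bigr),
\]
where $u$ runs over the unitaries of $T$. Set $r(m)=\lim_{n\to\om}\delta(\psi_m,\psi_n)$. We have just shown that $\lim_{m\to\om}r(m)=0$. Choose $m_k$ with $r(m_k)<2^{-k}$, so that $\delta(\psi_{m_k},\psi_{m_{k+1}})<2^{-k+1}$. After successive conjugations, the $\psi_{m_k}$ converge pointwise to a function $f$, and $\lim_{n\to\om}\delta(f,\psi_n)=0$. Hence some unitary conjugate $\psi$ of $\Psi$ has its range and cocycle in $T$.
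\end{proof}

Let $(X,w)\colon B\to T_\om$ be a tracial morphism, and let $t$ be fresh for $X$. The elements $w_gL_{g,k}w_g^*$ satisfy (\ref{E_Toep}) over $X(B)$. So $X$ extends uniquely to a morphism
\[
\ov X_t\colon B\fr D\to T_\om\qquad\text{with}\qquad\ov X_t(s_{1,k})=t_{1,k}.
\]
It is tracial because $B\fr D$ has a unique tracial state.

Suppose $t$ is also fresh for a unitary $z$, using the same sets $\Lambda_n$, and represent $z$ by unitaries $z_n\in T(\Lambda_n)$. There is an equivariant automorphism of $T$ which sends $s_{g,i}$ to $g(z_n)^*s_{g,i}\,g(z_n)$ for $i\in\{i(n,1),\ldots,i(n,n)\}$, and fixes $T_0$ and all other generators. Let $\gamma_z$ be the automorphism of $T_\om$ induced by this sequence. Checking on $\wh B$ and on the $s_{1,k}$ gives
\begin{equation}\label{E_Conj}
\ov{\Ad(z)X}_t=\Ad(z)\,\gamma_z\,\ov X_t .
\end{equation}

\begin{Prop}\label{P_Yoneda}
Suppose $A$ satisfies the UCT for $G$. Let $\psi\colon A\to B\fr D$ be a tracial morphism and let $\kappa\in KK^G(A,B)$. Suppose $[\psi]$ and $\kappa$ have the same image in $KK^G(A,(B\fr D)_\om)$. Then the class $X^\sharp$ of $\ov X_t\psi$ in $[A,T_\om]$ depends only on the class of $X$ in $[B,T_\om]$, and
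\[
d(X^\sharp,Y^\sharp)=d(X,Y)\circ\kappa .
\]
\end{Prop}

\begin{proof}
Write $\ph_t=\ov X_t\psi$. Call a second fresh family $t'$ disjoint from $t$ if, at stage $n$, its indices avoid $\Lambda_n$ and the first $n$ indices of $t$. Given two fresh families, there is a third which is disjoint from both. So, to prove independence of $t$, it is enough to show $\ph_t\sim\ph_{t'}$ when $t'$ is disjoint from $t$.

The families $\cos(r)t+\sin(r)t'$ also come from elements satisfying (\ref{E_Toep}). They give a homotopy of morphisms, so $[\ph_t]=[\ph_{t'}]$. Let $t''$ be disjoint from both families. Sequences of permutations of $\Lambda$, fixing $\Lambda_n$ at stage $n$, give equivariant automorphisms of $T_\om$ which fix $X$ and carry $(t,t')$ to $(t',t'')$ and to $(t,t'')$. By Lemma~\ref{L_Sym},
\[
d(\ph_t,\ph_{t'})=d(\ph_{t'},\ph_{t''})=d(\ph_t,\ph_{t''}).
\]
As before, these classes must vanish. So $\ph_t\sim\ph_{t'}$.

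Next let $z$ be a unitary. Take $t$ fresh for $X$ and $z$, and take $t'$ disjoint from $t$. The automorphism $\gamma_z$ fixes $X$ and $t'$. So (\ref{E_Conj}) gives
\[
\ov{\Ad(z)X}_t\psi\sim\gamma_z\ph_t\sim\gamma_z\ph_{t'}=\ph_{t'}.
\]
Thus $X^\sharp$ is well defined.

To prove the formula, we may now assume that $X$ and $Y$ agree modulo $J$, and use one fresh family for both. Then $\ov X_t$ and $\ov Y_t$ agree modulo $J$. Their ultrapowers are morphisms $(B\fr D)_\om\to T_{\om^2}$ which agree modulo the trace-kernel ideal $J'$ of $T_{\om^2}$. Restrict them to a separable invariant subalgebra $S\supseteq B\fr D$ over which $[\psi]=\kappa$. This gives a class $y\in KK^G(S,J')$. Now $y\circ[\psi]$ is the image of $d(X^\sharp,Y^\sharp)$, and $y\circ\kappa$ is the image of $d(X,Y)\circ\kappa$. So the formula holds in $KK^G(A,J')$.

Both sides of the formula kill $[1]$; for the right side, use that $\kappa_*[1]=[1]$, which follows from $[\psi]=\kappa$ and Lemma~\ref{L_KK}. On such classes, the map $KK^G(A,J)\to KK^G(A,J')$ is injective. This follows from Proposition~\ref{P_Torsor}, since unitary equivalence in $T_{\om^2}$ implies unitary equivalence in $T_\om$.
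\end{proof}

\begin{proof}[Proof of Theorem~\ref{T_Main}]
A cocycle conjugacy $A\fr D\to B\fr D$ preserves the unique tracial states, and hence the traces on the crossed products. By Lemma~\ref{L_KK}, it gives an invertible $\kappa$ satisfying (\ref{E_Inv}).

Conversely, let $\kappa$ be given. Proposition~\ref{P_Exist} provides a tracial morphism $\psi\colon A\to C=B\fr D$ as in Proposition~\ref{P_Yoneda}. Let $D'$ be a second copy of $D$, and set
\[
Q=A\fr D',\qquad P=C\fr D'=B\fr(D\fr D'),\qquad\iota=(\psi*D')_\om\colon Q_\om\to P_\om .
\]
Let $j_A\colon A\to Q$ and $j_B\colon B\to P$ be the inclusions. Since $P\cong B\fr D$ equivariantly, it is enough to verify the hypothesis of Lemma~\ref{L_Int} for $\psi$.

Proposition~\ref{P_Exist}, applied to $\kappa^{-1}$, shows that $[B,Q_\om]$ is not empty. By Proposition~\ref{P_Yoneda} and Corollary~\ref{C_Bij}, there is a tracial morphism $X\colon B\to Q_\om$ with $X^\sharp=j_A$ in $[A,Q_\om]$.

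Let $t$ be fresh for $X$. It consists of sequences of generators of $D'$. In $P_\om$ it is fresh for $\iota X$, and $\iota\ov X_t=\ov{\iota X}_t$. Therefore $(\iota X)^\sharp$ is the class of $\iota j_A=\psi$. The constant family $(s_{g,k})$ of generators of $D$ is fresh for $j_B$, and the corresponding extension of $j_B$ is the inclusion of $C$ in $P$. So $j_B^\sharp$ is also the class of $\psi$. By injectivity in Corollary~\ref{C_Bij}, there is a unitary $u\in P_\om$ with $\iota X=\Ad(u)j_B$.

Now choose $t$, still in $D'$, fresh for both $X$ and $u$. Since $X^\sharp=j_A$, there is a unitary $v\in Q_\om$ such that $Y=\Ad(v)\ov X_t$ satisfies $Y\psi=j_A$. Let $\beta$ be an automorphism of $P_\om$, induced by permutations of the generators of $D\fr D'$, which carries each $s_{g,k}$ to $t_{g,k}$. Thus $\beta|_C=\ov{(j_B)}_t$. Set
\[
\gamma=\Ad(\iota(v)u)\,\gamma_u\,\beta .
\]
This is induced by a sequence of cocycle automorphisms of $P$. By (\ref{E_Conj}),
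\[
\gamma|_C=\Ad(\iota(v))\,\ov{\Ad(u)j_B}_t=\Ad(\iota(v))\,\iota\ov X_t=\iota Y .
\]
In particular, $\gamma\psi=\iota j_A=\psi$. Lemma~\ref{L_Int} completes the proof.
\end{proof}

For finite groups, the cocycle can be removed and the trace condition simplifies. Put $e=|G|^{-1}\sum_g\lambda_g$.

\begin{Cor}\label{C_Finite}
Let $G$ be finite, and let $A,B\in\cB^G$ be nuclear tracial $G$-algebras. The actions on $A\fr D$ and $B\fr D$ are conjugate if and only if some invertible $\kappa\in KK^G(A,B)$ satisfies $(\kappa\rtimes G)_*[e]=[e]$ and $\tau\circ\kappa_*=\tau$ on $K_0(A)$.
\end{Cor}

\begin{proof}
Necessity is proved as before. For sufficiency, the natural restriction map $K_0(\wh A)\to K_0(A)$ sends $[e]$ to $[1]$ and multiplies the trace by $|G|$. So (\ref{E_Inv}) holds.

Let $(\psi,w)\colon A\to C=B\fr D$ be as in the last proof. Then $[\wh\psi(e)]=[e]$ in $K_0(\wh C)$, because this holds in the ultrapower. The algebra $\wh C$ has stable rank one by \cite{DHR}. So there is $x\in\wh C$ with $x^*x=e$ and $xx^*=\wh\psi(e)$. Write $x=ye$ with $y\in C$. From $\wh\psi(e)x=x$ we get $w_g\,g(y)=y$. Thus $y^*y$ is invariant, and $x^*x=e$ gives $y^*y=1$. So $y$ is unitary, and we can replace $\psi$ by the equivariant morphism $\Ad(y^*)\psi$.

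Lemma~\ref{L_Int} now gives a cocycle conjugacy whose cocycle $w'$ satisfies $\|w_g'-1\|<1$ for all $g$. The element $y'=|G|^{-1}\sum_gw_g'$ is invertible and satisfies $w_g'\,g(y')=y'$. Its polar part exhibits $w'$ as a coboundary.
\end{proof}

The next corollary is a dynamical version of the absorption theorems in \cite{HP}, for the free Bernoulli shift.

\begin{Cor}\label{C_Absorb}
Let $G$ be torsion free, and let $A$ be a nuclear tracial $G$-algebra for which the unital map $\C\to A$ is a $KK$-equivalence. Then $A\fr D$ is cocycle conjugate to $D$. This applies to every action on $\Zh$, and to every action on a contractible compact metric space with an invariant probability measure of full support.
\end{Cor}

\begin{proof}
By (\ref{E_HK}), the map $\C\to A$ is a $KK^G$-equivalence. Apply Theorem~\ref{T_Rigid}.
\end{proof}

\begin{Cor}\label{C_Z}
Let $G=\Z$, and let $A$ and $B$ be nuclear tracial $G$-algebras which satisfy the UCT and have trivial $K_1$. Then $A\fr D$ and $B\fr D$ are cocycle conjugate if and only if there is an isomorphism of $\Z[G]$-modules $K_0(A)\to K_0(B)$ preserving $[1]$ and $\tau$.
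\end{Cor}

\begin{proof}
Necessity follows from Theorem~\ref{T_Main}. Conversely, the UCT gives $KK(A,B)=\Hom(K_0(A),K_0(B))$. So the isomorphism defines an invertible invariant element of $KK(A,B)$. By the Pimsner-Voiculescu sequence for $KK^\Z$, it comes from some $\kappa\in KK^\Z(A,B)$, which is invertible by (\ref{E_HK}). Since $K_1(A)=0$, the map $K_0(A)\to K_0(\wh A)$ is onto. So (\ref{E_Inv}) holds.
\end{proof}

\begin{exa}
Let $G=\Z$ act by the shift on $X=\{0,1\}^\Z$ and $Y=\{0,1\}^{\Z\times\{1,2\}}$, with the uniform product measures. These systems have different entropies, but $C(X)\fr D$ and $C(Y)\fr D$ are cocycle conjugate.

Indeed, in both cases the products of distinct coordinate functions form a $\Z$-basis of $K_0$. So $K_0$ is the direct sum of $\Z[1]$ and a free $\Z[G]$-module. That module has a basis with infinitely many elements of trace $2^{-k}$ for each $k\geq2$, together with one (for $X$) or two (for $Y$) elements of trace $1/2$. For $X$, replace one basis element of trace $1/4$ by its sum with another. Then Corollary~\ref{C_Z} applies.
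\end{exa}

\section{Counterexamples and open questions}\label{S_Open}

We first show that three features of Theorem~\ref{T_Main} cannot be dropped. In \cite{ELN}, a free product of several nuclear factors is replaced by a single one. For infinite groups there is no equivariant version of that step.

\begin{exa}\label{E_Two}
Let $G$ be infinite, and let $A=C([0,1])\fr C([0,1])$ with the trivial action. The proof of Lemma~\ref{L_KK} shows that $\C\to A$ is a $KK$-equivalence, and hence a $KK^G$-equivalence. It preserves the trace. However, $A\fr D$ is not cocycle conjugate to $D$.

To see this, take weak closures of the crossed products in the representations given by their traces. For $D$ we get $L(G)*L(F_\infty)$, which is a free group factor by \cite{Dy}. It is solid \cite{Oz}: diffuse subalgebras have injective relative commutants. For $A\fr D$ we get an algebra containing $L(G)\mathbin{\ov\otimes}L(F_2)$, which is therefore not solid.
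\end{exa}

\begin{exa}\label{E_Nonam}
Amenability is needed. Let $F_2$ act trivially on $A=C([0,1])$. Then $\C\to A$ is a trace preserving equivariant homotopy equivalence. The weak closure of $D\rtimes_{\mathrm r}F_2$ is a free group factor, while that of $(A\fr D)\rtimes_{\mathrm r}F_2$ contains $L^\infty([0,1])\mathbin{\ov\otimes}L(F_2)$. So the actions are not cocycle conjugate.
\end{exa}

\begin{exa}
For infinite groups, the trace condition must be imposed on the crossed product. Let $\Z$ act on $A=C(S^1)$ by rotation through $2\pi\vartheta$, with Haar measure. Varying $\vartheta$ continuously and using (\ref{E_HK}), we see that all these algebras are $KK^\Z$-equivalent, compatibly with $[1]$ and the trace on $K_0(A)$. But the range of the trace on $K_0(\wh A)$ is $\Z+\vartheta\Z$. By Theorem~\ref{T_Main}, we get uncountably many actions which are pairwise not cocycle conjugate.
\end{exa}

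The obstruction in Example~\ref{E_Two} disappears for finite groups.

\begin{qst}
Let $G$ be finite. Does Corollary~\ref{C_Finite} hold when $A$ and $B$ are reduced free products of several nuclear tracial $G$-algebras in $\cB^G$?
\end{qst}

A classification of all outer actions of finite groups on these algebras would raise the following question, on which our methods give no information. A positive answer would imply that the fixed point algebras are again free group factors.

\begin{qst}
Is every outer action of a finite group on $L(F_\infty)$ conjugate to the free Bernoulli shift?
\end{qst}

The UCT entered only through Proposition~\ref{P_UCT}.

\begin{qst}
Without the UCT, does Theorem~\ref{T_Main} remain true if the trace condition is replaced by the requirement that $\kappa$ map to $[\theta]$ in $KK^G(A,N)$?
\end{qst}

Finally, Hirshberg and Phillips ask about state preserving isomorphisms of free products taken with respect to nontracial states. For KMS states, such isomorphisms intertwine the modular flows. This suggests the following problem.

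\begin{qst}
Is there a version of Theorem~\ref{T_Main} for actions of $\R$, with KMS states in place of invariant traces?
\end{qst}

\end{document}
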